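\documentclass[12pt]{article}
\usepackage{amsthm,amsmath,amssymb,enumerate}
\usepackage{fullpage}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\BA}{\mathbb A}
\newcommand{\CA}{\mathcal A}
\newcommand{\CB}{\mathcal B}
\newcommand{\CH}{\mathcal H}
\newcommand{\CO}{\mathcal O}
\newcommand{\CS}{\mathcal S}
\newcommand{\CT}{\mathcal T}
\newcommand{\CX}{\mathcal X}
\newcommand{\CY}{\mathcal Y}
\newcommand{\CZ}{\mathcal Z}
\newcommand{\ga}{\mathfrak a}
\newcommand{\gp}{\mathfrak p}
\newcommand{\gq}{\mathfrak q}
\newcommand{\br}{\mathbf r}
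\newcommand{\ch}{\mathrm{ch}}
\newcommand{\Fr}{\mathrm{Fr}}
\newcommand{\wh}{\widehat}
\newcommand{\ol}{\overline}
\newcommand{\lra}{\longrightarrow}
\newcommand{\pair}[1]{\langle #1\rangle}

\begin{document}
\title{On the Colmez Formula for Families of Arbitrary Signature}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\tableofcontents

\section{Introduction}

The averaged Colmez formula of Yuan--Zhang \cite{YZ} and Andreatta--Goren--Howard--Madapusi Pera \cite{AGHM} concerns abelian varieties whose first homology has rank one over a CM field. We extend it to every rank and every signature. The CM point is replaced by a projective family of abelian varieties, whose base need not be a Shimura variety.

\subsection{Statements}

Let $E$ be a CM field of degree $2g$, with complex conjugation $c$ and maximal real subfield $F$. Let $\eta$ be the quadratic character of $E/F$, and put $\Sigma=\mathrm{Hom}(E,\CC)$. All our $L$-functions are primitive and have no gamma factors. Denote by $h(\Phi)$ the Faltings height of an abelian variety of CM type $(O_E,\Phi)$, for the metric $\|\alpha\|^2=(2\pi)^{-g}\int|\alpha\wedge\bar\alpha|$. The averaged formula is
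\begin{equation}\label{averaged}
\frac1{2^g}\sum_\Phi h(\Phi)=-\frac12\frac{L'(0,\eta)}{L(0,\eta)}-\frac14\log(d_{E/F}d_F).
\end{equation}

Let $K\subset\CC$ be a Galois number field containing the conjugates of $E$. An \emph{arithmetic variety} is a regular integral scheme $\CX$, projective and flat over $O_K$. Its generic fiber is denoted by $X$. Geometric degrees are taken over $K$, and arithmetic degrees are divided by $[K:\QQ]$. We freely enlarge $K$ and pass to alterations \cite{dJ}, since this does not affect our statements.

A \emph{family of rank $n$} is an abelian scheme $\CA/\CX$ of relative dimension $ng$, with an action of $O_E$ and a polarization whose Rosati involution induces $c$. Put $H=H^1_{\mathrm{dR}}(\CA/\CX)$. For $\tau\in\Sigma$, the quotient $H_\tau=H\otimes_{O_E\otimes\CO_\CX,\tau}\CO_\CX$ is a vector bundle of rank $n$. After an alteration, its Hodge filtration extends to an exact sequence of vector bundles on $\CX$,
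$$0\lra W_\tau\lra H_\tau\lra Q_\tau\lra0.$$
Let $r_\tau$ and $s_\tau=r_{\tau c}$ be the ranks of $W_\tau$ and $Q_\tau$. We call $\br=(r_\tau)_\tau$ the \emph{signature}. At a complex point, $W_\tau$ and $Q_\tau$ are summands of $H^{1,0}$ and $H^{0,1}$. We give them the metric $\|\alpha\|^2=|\psi(\alpha,\bar\alpha)|/2\pi$, where $\psi$ is dual to the Riemann form. The line bundle $\det\ol W_\tau\otimes\det\ol Q_\tau$ has the same height at all algebraic points (Lemma \ref{flat}). Denote this height by $\beta_1(\tau)$.

Fix $\tau$, and write $(r,s)=(r_\tau,s_\tau)$, $\lambda=c_1(W_\tau)$ and $\wh\lambda=\wh c_1(\ol W_\tau)$. We have $\lambda^{rs+1}=0$ in cohomology, so $rs$ is the largest dimension in which $\lambda$ can have nonzero degree. If $r\ge1$, $\dim X=rs$ and $\deg\lambda^{rs}\ne0$, define
$$h(\CA,\tau)=\frac{\wh\deg\,\wh\lambda^{rs+1}}{(rs+1)\deg\lambda^{rs}}-\frac r{2n}\big(\beta_1(\tau)+\beta_1(\tau c)\big).$$
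The last term removes the dependence on the scale of the metric.

To describe the analytic side, let $G=\mathrm{Gal}(K/\QQ)$. For $\sigma,\tau\in\Sigma$, expand the following class function in irreducible characters:
$$b_{\sigma,\tau}(\gamma)=\frac1{|G|}\#\{v\in G:v\gamma v^{-1}\sigma=\tau\}=\sum_\chi m_\chi(\sigma,\tau)\chi(\gamma).$$
With $\CH_a=1+\frac12+\cdots+\frac1a$, put
$$Z_k(\sigma,\tau)=\sum_{\chi(c)=(-1)^k\chi(1)}m_\chi(\sigma,\tau)\left(\frac{L'(1-k,\chi)}{L(1-k,\chi)}+\frac{\chi(1)}2\CH_{k-1}\right).$$
For a vector bundle $V$, let $S_j(V)$ be the complete symmetric polynomial of degree $j$ in its Chern roots. For a sequence of integers $\mu$, put $S_\mu=\det(S_{\mu_i-i+j})$ and $\mu-k=(\mu_1-k,\mu_2,\mu_3,\dots)$. Finally set
$$q_k=(k-1)!\sum_\mu f^\mu S_{\mu-k}(W_\tau).$$
Here $\mu$ runs through the partitions of $rs+1$ with at most $r$ parts, and $f^\mu$ is the number of standard tableaux of shape $\mu$.

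\begin{thm}\label{main}
Let $\CA/\CX$ be a family of any rank and signature, with $r\ge1$, $\dim X=rs$ and $\deg\lambda^{rs}\neq0$. Then
$$h(\CA,\tau)=\frac rn\,u(\br,\tau)-\sum_{k=2}^n\sum_{\sigma\in\Sigma}Z_k(\sigma,\tau)\,\frac{\deg\big(q_k\cdot\ch_{k-1}(W_\sigma)\big)}{(rs+1)\deg\lambda^{rs}}.$$
The number $u(\br,\tau)$ depends only on $(\br,\tau)$ and is additive in $\br$. Moreover,
$$\frac1{2^{g-1}}\sum_Tu(\br^T,\tau)=-\frac{r-s}{2g}\cdot\frac{L'(0,\eta)}{L(0,\eta)}.$$
Here $T$ runs through the sets of real places of $F$ not containing $\tau|_F$, and $\br^T$ is obtained by exchanging $r_\sigma$ and $r_{\sigma c}$ above $T$.
\end{thm}

For $n=1$ the sum over $k$ is empty, and the second identity is equivalent to (\ref{averaged}); see \S\ref{degree one}. We use (\ref{averaged}) to prove that identity, and nowhere else. The terms with $k\ge2$ need no averaging, and the formula has no error term at the ramified primes.

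Theorem \ref{main} comes from a formula which holds in every dimension. Let $\iota$ be the arithmetic first Chern class of the trivial bundle with $\|1\|=e^{-1}$. Then $\iota^2=0$ and $\wh\deg(\iota\alpha)=\deg(\alpha|_X)$. For a class $\alpha$ in the arithmetic Chow ring with real coefficients, write $\alpha\equiv0$ if
$$\wh\deg(f^*\alpha\cdot\ol M_1\cdots\ol M_m)=0$$
for every morphism $f:\CY\to\CX$ of arithmetic varieties and all hermitian line bundles $\ol M_i$ on $\CY$. Put
$$\beta_k(\tau)=-\sum_{\sigma\in\Sigma}Z_k(\sigma,\tau)\,\ch_{k-1}(W_\sigma),\qquad k\ge2.$$

\begin{thm}\label{schur}
For every family, every $\tau$, and every partition $\mu$ with $\mu_1>s_\tau$,
$$\wh S_\mu(\ol W_\tau)\equiv\iota\sum_{k=1}^n(k-1)!\,\beta_k(\tau)\,S_{\mu-k}(W_\tau).$$
\end{thm}

These Schur polynomials span all the relations among the Chern classes of the tautological bundle on the Grassmannian $\mathrm{Gr}(r,n)$. For example, in signature $(2,2)$ at $\tau$ we get
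$$\wh\lambda^5\equiv\iota\Big(\tfrac52\lambda^4\beta_1+2\lambda^3\beta_2+4\,\ch_2(W_\tau)\beta_3-24\lambda\beta_4\Big).$$

Put $\Theta_k=\wh\ch_k(\ol W_\tau)+\wh\ch_k(\ol Q_\tau)$. Maillot and R\"ossler \cite{MR1,MR2} proposed a higher-degree analogue of the Colmez conjecture. We consider it in the numerical form $\Theta_k\equiv\iota\beta_k(\tau)$, for $k\ge2$.

\begin{cor}\label{MR}
Let $k\ge2$. For every family,
$$(\Theta_k-\iota\beta_k(\tau))\cdot\wh\lambda^j\equiv0\qquad\text{if }j\ge0\text{ and }k+j\ge rs-1.$$
The factor $\wh\lambda^j$ may be replaced by any homogeneous polynomial of degree greater than $rs-k$ in the Chern classes of $\ol W_\tau$ and $\ol Q_\tau$. It may be omitted if $\min(r,s)\le1$.
\end{cor}

\begin{remark}
For $E/\QQ$ abelian, Maillot and R\"ossler proved their conjecture, with certain primes inverted, by the arithmetic Lefschetz formula \cite{MR2}. The closest results for general $E$ concern the Shimura varieties themselves: Yuan \cite{Yu1} treated quaternionic Shimura curves, and Guo \cite{Gu} treated unitary ball quotients, after Bruinier--Howard \cite{BH} for $F=\QQ$. Those formulas involve only $\zeta_F$ and $L(s,\eta)$. Non-abelian Artin $L$-functions appear over function fields in the work of Feng--Yun--Zhang \cite{FYZ}. Theorem \ref{schur} allows an arbitrary CM field, an arbitrary signature and an arbitrary projective base at the same time.
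\end{remark}

\begin{remark}
Two natural statements are not proved here. The first is the value of each individual $u(\br,\tau)$, which is the subject of the original conjecture of Colmez \cite{Co}; see \cite{Co,Ob,BM,YY} for known cases. The second is the identity $\Theta_k\equiv\iota\beta_k$ without the extra factor when $\min(r,s)\ge2$. In signature $(2,2)$, Corollary \ref{MR} gives it for all $k\ge3$, but our method does not give it for $k=2$. We also do not treat degenerating families.
\end{remark}

\subsection{Positivity}

In Part I (\S\ref{sec hodge}--\S\ref{sec nef}) we modify $W_\tau$ at the primes $p\le x$ by repeated Frobenius descent. The change in the arithmetic Chern character is a truncated logarithmic derivative of an Euler product, plus an Artin conductor. This is a version for families of Colmez's computation of $p$-adic periods \cite{Co}, and the modified bundle is modeled on the Hodge--Tate lattice used in \cite{PS}. We then show that the modified bundle becomes nef after adding $O(1/x)$ times an ample bundle and a constant $O(\log x)$. The estimate on horizontal curves uses Bost's slope method \cite{Bo1}.

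\subsection{Heights}

In Part II (\S\ref{sec rigid}--\S\ref{sec proofs}) we apply the arithmetic Hodge index theorem and let $x\to\infty$. It follows that the error in the formula for $\wh S_{s+1}(\ol W_\tau)$ is a constant multiple of $\iota S_s(W_\tau)$, with the same constant on all subvarieties of the base. After adding constant factors, we put any family into one projective base with a product of Shimura curves over $\QQ$. The formula of Kudla--Rapoport--Yang \cite{KRY} then shows that the constant is zero.

\part{Positivity}

\section{Hodge bundles}\label{sec hodge}

This section collects the formal properties of the classes above and reduces Theorem \ref{schur} to the partition $\mu=(s+1)$. We use the characteristic classes of \cite{GS}, and we drop $\tau$ from $W_\tau$, $Q_\tau$ and $\beta_k(\tau)$. Let $\Omega\subset H$ be the Hodge subbundle.

\subsection{Flat classes}

The sheaf $H$ is locally free of rank $n$ over $O_E\otimes\CO_\CX$. Indeed, at a geometric point of characteristic $p$, crystalline cohomology is a torsion-free module of rank $n$ over a product of discrete valuation rings, and Nakayama's lemma applies.

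The bundle $H_\sigma$ has a flat connection on $X$, and the polarization gives $W_{\sigma c}\simeq Q_\sigma^\vee$ on $X$. So in cohomology,
\begin{equation}\label{geometric}
\ch_j(Q_\sigma)=-\ch_j(W_\sigma),\qquad \ch_j(W_{\sigma c})=(-1)^{j+1}\ch_j(W_\sigma)\qquad(j\ge1).
\end{equation}
It also follows that $S_j(W)=0$ for $j>s$, and that the Chern roots of $W_\sigma$ have vanishing $n$-th powers. Hence $\beta_k=0$ for $k>n$.

Call an arithmetic class $\alpha$ of codimension $j$ \emph{flat} if its curvature is zero and it has degree zero on every $j$-dimensional subvariety of a closed fiber. Flat classes form an ideal which contains $\iota$, and they are stable under pull-back. The product of a flat class with a class supported on closed fibers is $\equiv0$. For a $(j-1)$-cycle $Z$ on $X$, let $\alpha(Z)$ be the degree of $\alpha$ on its closure. The induction formula for heights gives, for flat $\alpha$,
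\begin{equation}\label{functional}
\wh\deg(f^*\alpha\cdot\ol M_1\cdots\ol M_m)=\alpha\big(f_*(M_1\cdots M_m\cdot Y)\big).
\end{equation}

\begin{lem}\label{flat}
The classes $\Theta_k$ are flat for $k\ge1$, and $\Theta_1\equiv\beta_1\iota$ for a real number $\beta_1$.
\end{lem}

\begin{proof}
The Chern forms of $\ol W$ and $\ol Q$ come from invariant forms on the symmetric domain of $\mathrm U(r,s)$. These satisfy the relations of the cohomology of the compact dual, so $\Theta_k$ has zero curvature.

On the fiber over $\gp\mid p$, decompose $H=\bigoplus H_i$ according to the ring maps $i:O_E\to O_K/\gp$. If $\tau$ reduces to $i$, then $[H_i]$ is a positive multiple of $[H_\tau]$ in $K_0$, by local freeness. The Hodge and conjugate filtrations give $[H_{i^p}]=\Fr^*[H_i]$. Iterating, we find that $\ch_k(H_i)$ is numerically equal to $p^{fk}\ch_k(H_i)$ for some $f\ge1$. So it is numerically zero.

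The monodromy of $\det H_\tau$ consists of units of $O_E$ of absolute value $1$, so it is finite. Hence a power of $\det H_\tau$ is trivial on $X$. A trivializing section has locally constant norm. Its divisor is vertical and numerically trivial on the fibers. By Zariski's lemma, a further power of this hermitian line bundle comes from the ring $H^0(\CX,\CO_\CX)$.
\end{proof}

We will use the formal identity
\begin{equation}\label{series}
\sum_j\wh S_j(\ol W)t^j=\Big(\sum_{i=0}^s(-1)^i\wh c_i(\ol Q)t^i\Big)\exp\Big(\sum_{k\ge1}(k-1)!\,\Theta_kt^k\Big).
\end{equation}
It shows that $\wh S_j(\ol W)$ is flat for $j>s$.

\subsection{Segre classes}

Let $\ol V$ be a hermitian bundle of rank $r$, and let $\pi:\PP(V)\to\CX$ be its bundle of line quotients. Put $T_{m+1}(\ol V)=\pi_*\big(\wh c_1(\ol{\CO(1)})^{r+m}\big)$. The next lemma is a form of Mourougane's computation \cite{Mou}.

\begin{lem}\label{segre}
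For $m\ge0$,
$$T_{m+1}(\ol V)=\wh S_{m+1}(\ol V)+\frac\iota2\Big(\sum_{a=1}^{r+m-1}\CH_a\,S_m(V)-\sum_{a=1}^m\CH_a\,a!\,\ch_a(V)S_{m-a}(V)\Big).$$
\end{lem}

\begin{proof}
The two sides have the same curvature for every metric \cite{Mou}. By deformation over $\PP^1$, their difference does not depend on the metric, and it does not change when an extension is replaced by a direct sum. By the splitting principle, we may assume that $\ol V$ is an orthogonal sum of line bundles $\ol L_i$, with classes $\wh x_i$. The case $r=1$ is clear.

The map $L_r\to\CO(1)$ vanishes on $\PP(V/L_r)$. Its squared norm is $t_r$, where $(t_1,\dots,t_r)$ is the moment map to the standard simplex. Integration along the fibers gives
$$T_{m+1}(\ol V)-\wh x_rT_m(\ol V)-T_{m+1}(\ol{V/L_r})=\frac\iota2\cdot\frac{(r+m-1)!}{m!}\int(-\log t_r)\Big(\sum t_ix_i\Big)^mdt.$$
By Dirichlet's integral, the coefficient of $\frac\iota2x^\alpha$ on the right is $\CH_{r+m-1}-\CH_{\alpha_r}$. The classes $\wh S_j$ satisfy the same recursion with right-hand side zero. In the lemma, the coefficient of $\frac\iota2x^\alpha$ is
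$$\sum_{a<r+m}\CH_a-\sum_i\sum_{a\le\alpha_i}\CH_a,$$
which satisfies the required recursion. The result follows by induction on $r+m$.
\end{proof}

In particular, Chern classes are polynomials in the $T_j$ and $\iota$. By the projection formula, the relation $\equiv$ is preserved under multiplication by Chern classes of hermitian bundles.

\subsection{The defect}

For $j>s$, define the flat class
$$\Delta_j(\CA)=\wh S_j(\ol W)-\iota\sum_{k\ge1}(k-1)!\,\beta_kS_{j-k}(W),$$
and put $\Delta=\Delta_{s+1}$. A family is \emph{constant} if it is pulled back from $O_K$.

\begin{lem}\label{operations}
The following hold up to $\equiv$.
\begin{enumerate}[(1)]
\item $\Delta_j$ is unchanged if $\ol W$ and $\ol Q$ are twisted by the same hermitian line bundle from $O_K$.
\item If $E'\supset E$ is a CM field and $\tau'$ extends $\tau$, then $\Delta_j$ is the same for $(\CA,\tau)$ and for $(\CA\otimes_{O_E}O_{E'},\tau')$.
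\item If $\CB$ is constant and $Q_\tau(\CB)=0$, then $\Delta(\CA\times\CB)\equiv\Delta(\CA)$.
\item If $\CB$ is constant of rank $m\ge1$ and $W_\tau(\CB)=0$, then $\Delta(\CA\times\CB)\equiv\Delta_{s+m+1}(\CA)$.
\end{enumerate}
\end{lem}

\begin{proof}
A twist of degree $a$ adds $(r+j-1)a\iota S_{j-1}(W)$ to $\wh S_j(\ol W)$, and adds $na$ to $\beta_1$. The two effects cancel if $j=s+1$, and both vanish if $j>s+1$. This proves (1).

In (2) we polarize by the trace form. The bundles at $\sigma'$ are constant twists of those at $\sigma=\sigma'|_E$, and $\sum_{\sigma'\mid\sigma}b_{\sigma',\tau'}=b_{\sigma,\tau}$. So (2) follows from (1).

In (3) and (4), the classes $\beta_k$ with $k\ge2$ do not change. In (3), both terms of $\Delta$ increase by $\wh\deg\,\ol W_\tau(\CB)\cdot\iota S_s(W)$. In (4), $\ol W$ does not change, and $\beta_1$ is multiplied by $S_{s+m}(W)=0$.
\end{proof}

\begin{lem}\label{reduction}
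Theorem \ref{schur} holds if $\Delta(X)=0$ for every family with $\dim X=s\ge1$.
\end{lem}

\begin{proof}
By (\ref{functional}), the hypothesis gives $\Delta\equiv0$ for every family with $s\ge1$. For $s=0$ this is Lemma \ref{flat}. Lemma \ref{operations}(4) then gives $\Delta_j\equiv0$ for all $j>s$. If $\mu_1>s$, every entry in the first row of the determinant $\wh S_\mu(\ol W)$ is an $\wh S_j(\ol W)$ with $j>s$. Expansion along this row gives the theorem.
\end{proof}

\section{Frobenius descent}\label{sec frob}

We now construct the modified Hodge bundles and compute their Chern characters. The $L$-functions enter through this computation.

\subsection{The modification}

For $\sigma\ne\tau$, let $\ga_{\sigma,\tau}\subset O_K$ be the ideal generated by all $\sigma(a)-\tau(a)$ with $a\in O_E$. Put
$$\rho(\sigma,\tau)=\frac{\log\mathrm N\ga_{\sigma,\tau}}{[K:\QQ]},\qquad\rho(\tau,\tau)=0.$$
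For a class function $b$ on $G$, let $b(\Fr_p^j)$ be its mean on the coset $\Fr_\gp^jI_\gp$. Here $\Fr_\gp$ is an arithmetic Frobenius at $\gp\mid p$, and $I_\gp$ is the inertia group. Define
$$B_k(x)=\sum_{\sigma\in\Sigma}\Big(\rho(\sigma,\tau)+\sum_{p^j\le x,\ j\ge1}\frac{b_{\tau,\sigma}(\Fr_p^j)\log p}{p^{jk}}\Big)\ch_{k-1}(Q_\sigma).$$

\begin{pro}\label{descent}
Let $x$ exceed all primes ramified in $K$. After an alteration of $\CX$ depending on $x$, there are locally free subsheaves $W'\subset W$ and $Q'\subset Q$, equal to $W$ and $Q$ on $X$, with the following properties.
\begin{enumerate}[(1)]
\item At any algebraic point, the height of a line quotient of $\ol W$ exceeds that of the corresponding quotient of $\ol W{}'$ by at most $O(\log x)$. The implied constant depends only on $E$.
\item Let $p$ be any prime, and let $q$ be the least power of $p$ exceeding $x$. Modulo $p$, the pull-back of $W'$ by the $q$-power Frobenius is a quotient of $H$.
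\item For $k\ge1$, we have $\wh\ch_k(\ol W{}')+\wh\ch_k(\ol Q{}')\equiv\Theta_k-\iota B_k(x)$.
\end{enumerate}
\end{pro}

We use the following fact from Dieudonn\'e theory; see \cite[\S4.5]{AL}, which rests on \cite{BS}, and compare \cite{La}. Let $R$ be a $p$-torsion-free perfectoid ring. Put $\BA=A_{\inf}(R)$, with Frobenius $\varphi$, and fix a generator $\xi$ of the kernel of $\theta:\BA\to R$. An abelian scheme over $R$ has a finite projective $\BA$-module $M_0$ with $M_0/\xi M_0=H$. If $M_1\subset M_0$ is the preimage of $\Omega$, the divided Frobenius is an isomorphism
\begin{equation}\label{window}
\varphi^*M_1\simeq M_0.
\end{equation}
These data are functorial in the abelian scheme and commute with base change in $R$.

\begin{proof}[Proof of Proposition \ref{descent}]
We make no change at $p>x$. There $W$ is a direct summand of $\Omega$, and the conjugate filtration gives a surjection $H\to\Fr^*\Omega$ modulo $p$. This proves (2) for such $p$.

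After an alteration, $H/\Omega$ has an $O_E$-stable filtration whose graded pieces are vector bundles $F_\sigma$, one for each $\sigma\in\Sigma$, on which $O_E$ acts through $\sigma$. We arrange that the top quotient is $F_\tau=Q$. On $X$ we have $F_\sigma=Q_\sigma$.

Fix $p\le x$ and $\gp\mid p$, and let $p^J\le x<p^{J+1}$. Let $\CX^+$ be the normalization of $\CX$ in an algebraic closure of its function field. Over an affine open subset of $\CX$, the $\gp$-adic completion $R$ of the ring of $\CX^+$ is perfectoid. Take $\xi=p-[p^\flat]$, for a fixed system of roots of $p$ in $\ol\ZZ$.

\smallskip\noindent\emph{Step 1: a chain of lattices.}
By (\ref{window}), the modules $M_j=(\varphi^{-j})^*M_0$ form a decreasing chain of $\BA\otimes O_E$-modules, with $M_j/M_{j+1}=(\varphi^{-j})^*(H/\Omega)$. Let $M'$ be the kernel of $M_0\to Q$. Then $M'/M_{J+1}$ is filtered with graded pieces
\begin{equation}\label{pieces}
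(\varphi^{-j})^*F_\sigma,\qquad0\le j\le J,\quad(j,\sigma)\ne(0,\tau).
\end{equation}

Let $\gq=\tau^{-1}\gp$, let $e$ be its ramification index over $p$, and let $\varpi\in O_E$ be a uniformizer at $\gq$. The map $\theta\otimes\tau:\BA\otimes O_E\to R$ factors through a direct factor, which is the ring of ramified Witt vectors of $R^\flat$. So its kernel is generated by a nonzerodivisor $\xi_\tau$, equal to $\varpi-[\tau(\varpi)^\flat]$ in that factor and to $1$ in the others \cite{FF}. Since $M_0/\xi_\tau M_0=H_\tau$, we have an exact sequence
\begin{equation}\label{reverse}
0\lra Q\overset{\xi_\tau}\lra M'/\xi_\tau M'\lra W\lra0.
\end{equation}

Reduce the piece (\ref{pieces}) modulo $\xi_\tau$. If $j=0$, we get $F_\sigma/\ga_{\sigma,\tau}F_\sigma$. If $j\ge1$, we get a vector bundle on $R/\ga$, where
$$\ga=\big(\theta\varphi^{-j}\xi,\ \ \tau(a)-\theta\varphi^{-j}\widetilde{\sigma(a)}\ :\ a\in O_E\big)$$
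and the tilde denotes a lift to $\BA$. The first generator is a unit times $p^{1/p^j}$. The isomorphism $\Fr^j:R/p^{1/p^j}\to R/p$ takes $\ga$ to the ideal generated by all $\tau(a)^{p^j}-\sigma(a)$. This is the unit ideal unless
\begin{equation}\label{congruence}
\sigma(a)\equiv\tau(a)^{p^j}\pmod\gp\qquad\text{for all }a\in O_E.
\end{equation}
If (\ref{congruence}) holds, then $\sigma$ and $\tau^{p^j}$ agree on the roots of unity of order prime to $p$ in $E_\gq$. The ideal is then generated by $\tau(\varpi)^{p^j}-\sigma(\varpi)$, which has valuation $1/e$. Thus $\ga=(p^{1/(ep^j)})$. The pull-back of the resulting vector bundle by $\Fr^j$ is the restriction of $F_\sigma$.

In each case, $\xi_\tau$ divides a power of $p$ on the $p$-torsion-free module (\ref{pieces}). So it acts injectively, and reduction modulo $\xi_\tau$ preserves the filtration. We obtain a chain of vector bundles over $R$,
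$$M_{J+1}/\xi_\tau M_{J+1}=V_0\subset V_1\subset\cdots\subset V_N=M'/\xi_\tau M',$$
whose successive quotients are the bundles just computed. Each inclusion is locally diagonal, with entries $1$ and one fractional power of $p$. Modulo $p$, the bundle $(\Fr^{J+1})^*V_0$ is a quotient of $M_0\otimes_\BA R/p=H/pH$.

\smallskip\noindent\emph{Step 2: descent to finite level.}
The quotient $\CT=V_N/V_0$ is killed by $p^{\delta_\gp}$, where
$$\delta_\gp\le\sum_{\sigma\neq\tau}v_\gp(\ga_{\sigma,\tau})+\frac1{p-1},\qquad v_\gp(p)=1.$$
Here we use that exactly $e$ embeddings $\sigma$ satisfy (\ref{congruence}) for each $j$. Fix an integer $m\ge\delta_\gp+1$. Modulo $p^m$, the chain and the sequence (\ref{reverse}) glue on $\CX^+$. These data, the local diagonal forms, and the maps involving Frobenius are finitely presented. So they descend to a finite cover of $\CX$.

After pull-back to any scheme flat over $\ZZ$, the cokernel $\CT$ is still filtered by the same quotients. Indeed, the diagonal forms lift locally to a chain of lattices with the same cokernel.

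Let $W'\subset W$ be the preimage of the image of $V_0\to W/p^mW$, and let $Q'$ be the kernel of $Q\to\CT$. Then
\begin{equation}\label{torsion}
0\lra Q/Q'\lra\CT\lra W/W'\lra0
\end{equation}
is exact. After a blow-up and an alteration, $W'$ is locally free. Now $\CT$ and $W/W'$ have projective dimension at most one. The same holds for $Q/Q'$, so $Q'$ is locally free. We carry this out on one alteration for all the finitely many $\gp$.

\smallskip\noindent\emph{Step 3: the three properties.}
The bound for $\delta_\gp$ gives (1), since $\sum_{p\le x}\log p/(p-1)=O(\log x)$. Since $p^mW\subset pW'$, the bundle $W'/pW'$ is a quotient of $V_0$. This gives (2).

By (\ref{torsion}), the class $\Theta_k-\wh\ch_k(\ol W{}')-\wh\ch_k(\ol Q{}')$ is the sum over $\gp$ of the localized Chern characters $\ch_k(\CT)$. Consider a graded piece $V$ of type $(j,\sigma)$, on the divisor $D$ defined by $p^t$ above $\gp$. The normal bundle of $D$ is trivial, so $V$ contributes $\ch_{k-1}(V)\cap[D]$. Numerically, $\ch_{k-1}(V)=p^{-j(k-1)}\ch_{k-1}(F_\sigma)$. Intersection numbers on a whole fiber equal those on the generic fiber. So the contribution is
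$$\equiv\frac{t\log p}{p^{j(k-1)}\,\#\{\gp\mid p\}}\ \iota\,\ch_{k-1}(Q_\sigma).$$
For $j=0$, these coefficients add up to $\rho(\sigma,\tau)$. For $j\ge1$, the number $p^jt$ is $1/e$ if (\ref{congruence}) holds and $0$ otherwise. This is the proportion of $\gamma\in\Fr_\gp^jI_\gp$ with $\gamma\tau=\sigma$. Its mean over $\gp\mid p$ is $b_{\tau,\sigma}(\Fr_p^j)$, which proves (3).
\end{proof}

\subsection{The functional equation}

\begin{lem}\label{limit}
Put $\kappa=\frac1{2g}\log d_E+\Gamma'(1)-\log2\pi$. For $k\ge2$ we have, in cohomology,
$$\lim_{x\to\infty}B_k(x)=\beta_k-\Big(\kappa+\frac12\CH_{k-1}\Big)\ch_{k-1}(W).$$
\end{lem}

\begin{proof}
For $\gamma\neq1$ in the decomposition group of $\gp$, let $i(\gamma)$ be the least value of $v_\gp(\gamma a-a)$ on $O_K$. For $\sigma\ne\tau$ we have $\sum_{\gamma\tau=\sigma}i(\gamma)=v_\gp(\ga_{\sigma,\tau})$. This is \cite[IV, Prop.~3]{Se}, whose proof does not need the subgroup to be normal. Let $\mathfrak f(\chi)$ be the Artin conductor. Its definition then gives
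$$\rho(\sigma,\tau)=-\sum_\chi m_\chi(\sigma,\tau)\log\mathfrak f(\chi)+\frac{\delta_{\sigma,\tau}}{2g}\log d_E.$$
For $\sigma=\tau$, this is the conductor--discriminant formula.

Since $b_{\tau,\sigma}(\gamma)=b_{\sigma,\tau}(\gamma^{-1})$, the Euler product and (\ref{geometric}) give
$$-\lim B_k(x)=\sum_{\sigma,\chi}m_\chi(\sigma,\tau)\Big(-\frac{L'(k,\bar\chi)}{L(k,\bar\chi)}-\log\mathfrak f(\chi)\Big)\ch_{k-1}(W_\sigma)+\frac{\log d_E}{2g}\ch_{k-1}(W).$$
The characters which occur factor through the normal closure of $E$, where $c$ is central. By (\ref{geometric}), those with $\chi(c)\ne(-1)^k\chi(1)$ cancel between $\sigma$ and $\sigma c$. For the others, the functional equation reads
$$-\frac{L'(k,\bar\chi)}{L(k,\bar\chi)}-\log\mathfrak f(\chi)=\frac{L'(1-k,\chi)}{L(1-k,\chi)}+\chi(1)\big(\CH_{k-1}+\Gamma'(1)-\log2\pi\big).$$
The lemma follows, because $\sum_\chi m_\chi(\sigma,\tau)\chi(1)=\delta_{\sigma,\tau}$.
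\end{proof}

\section{An almost nef line bundle}\label{sec nef}

Proposition \ref{descent} controls the modified bundle on vertical curves. Here we control it on horizontal curves. Fix an ample hermitian line bundle $\ol L$ on $\CX$. Degrees at algebraic points are divided by the degree of the field of definition. The letter $C$ denotes constants depending only on the family and on $\ol L$.

\begin{lem}\label{slope}
For every integer $m\ge2$, every $P\in X(\ol\QQ)$ and every line quotient $\ell$ of $\ol\Omega_P$,
$$\wh\deg\,\ell\ge-\frac Cmh_{\ol L}(P)-C\log m.$$
\end{lem}

\begin{proof}
Let $M$ be a symmetric, rigidified, relatively very ample line bundle on $\CA$, with its cubical metric. Put $V=H^0(\CA_P,M^{\otimes m})$, with the $L^2$-norm for the Haar probability measure. By Bost \cite{Bo1,Bo2}, $\ol V$ is semistable of slope
$$-\tfrac12h_{\mathrm{Fal}}(A_P)+\tfrac14\log\mathrm{rank}\,V+\mathrm{const},$$
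where the constant depends only on the dimension. So every nonzero quotient of $\ol V$ has slope at least $-Ch_{\ol L}(P)-C$.

The line $\ell^\vee\subset\mathrm{Lie}\,A_P$ is tangent to a formal one-parameter subgroup. Let $V^j\subset V$ consist of the sections which vanish to order at least $j$ along it. As $M^{\otimes m}$ separates $m$-jets, the leading coefficient gives a nonzero map of lines $V^j/V^{j+1}\to\ell^{\otimes j}$ on the generic fiber, for $0\le j\le m$.

At a finite place, let $D$ be an invariant vector field generating $\ell^\vee$. The map sends a section, written as a function $f$ near the origin, to $D^jf(0)/j!$. So its denominator divides $j!$. At an archimedean place its norm is at most $e^{Cm}$, by Cauchy's estimate on a ball of fixed radius in $\mathrm{Lie}\,A_P$. This bound is uniform in $P$ because $\CX(\CC)$ is compact. Therefore
$$\wh\deg(V^j/V^{j+1})\le j\,\wh\deg\,\ell+\log j!+Cm.$$
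Take the mean over $0\le j\le m$, and apply the slope bound to $V/V^{m+1}$. We get
$$-Ch_{\ol L}(P)-C\le\frac m2\,\wh\deg\,\ell+m\log m+Cm,$$
which is the assertion.
\end{proof}

A hermitian line bundle is \emph{nef} if its curvature is semipositive and its degree on every vertical or horizontal curve is nonnegative. Intersection numbers of nef bundles on effective cycles are nonnegative \cite{Zh}.

\begin{pro}\label{nef}
There is a constant $C$ such that, for all large $x$, the class
$$\ol N_x=\ol{\CO(1)}+\frac Cx\,\ol L+C\log x\cdot\iota$$
is nef on $\PP(W')$.
\end{pro}

\begin{proof}
The curvature is semipositive because Hodge bundles are Griffiths semipositive. Choose an integer $C$ such that $H\otimes L^{\otimes C}$ is globally generated on the original $\CX$. By Proposition \ref{descent}(2), the bundle $q\,\CO(1)+CL$ is nef on the fiber above $p$, for some $q>x$. This handles vertical curves.

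The map $\Omega\to W$ is an orthogonal projection at the archimedean places. So the bound of Lemma \ref{slope} also holds for line quotients of $\ol W$. Take $m=\lceil x\rceil$ and apply Proposition \ref{descent}(1). After increasing $C$, this handles horizontal curves.
\end{proof}

\part{Heights}

\section{Rigidity}\label{sec rigid}

In this section we show that, on an irreducible base, the defect $\Delta$ is determined by one real number. The tool is the arithmetic Hodge index theorem of Moriwaki \cite{Mo} and Yuan--Zhang \cite[Thm.~1.3]{YZ2}. It concerns an arithmetic variety with generic fiber of dimension $D$, and nef bundles $\ol L_1,\dots,\ol L_{D-1}$ with big generic fibers. It states that
$$M\cdot L_1\cdots L_{D-1}=0\quad\Longrightarrow\quad\ol M{}^2\cdot\ol L_1\cdots\ol L_{D-1}\le0.$$
By perturbing the $\ol L_i$ and $\ol M$, one may replace bigness by the condition that $M'\cdot L_1\cdots L_{D-1}>0$ for some $M'$.

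\begin{pro}\label{rigid}
Assume that $r,s\ge1$, and that $S_s(W)$ has nonzero degree on some $s$-dimensional subvariety of $X$. Then there is $c_0\in\RR$ such that
$$\Delta(Z)=c_0\deg(S_s(W)\cdot Z)$$
for every $s$-dimensional subvariety $Z$ of $X$.
\end{pro}

\begin{proof}
Let $d=\dim X$. We may assume $d>s$.

\smallskip\noindent\emph{Step 1: the Segre class of $\ol W{}'$.}
Apply (\ref{series}) to $(\ol W{}',\ol Q{}')$, and insert Proposition \ref{descent}(3). In the coefficient of $t^{s+1}$, each $\wh c_i(\ol Q{}')$ is multiplied by a flat class. It differs from $\wh c_i(\ol Q)$ by a vertical class, so it may be replaced by $\wh c_i(\ol Q)$. This gives
$$\wh S_{s+1}(\ol W{}')\equiv\wh S_{s+1}(\ol W)-\iota\sum_{k=1}^{s+1}(k-1)!\,B_k(x)S_{s+1-k}(W).$$
Now apply Lemma \ref{limit} and Lemma \ref{segre}. The terms $\frac12\CH_a\,a!\,\ch_a(W)S_{s-a}(W)$ coming from the two lemmas cancel. The terms involving $\kappa$ add up to $s\kappa S_s(W)$, by Newton's identity. Hence
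\begin{equation}\label{approx}
T_{s+1}(\ol W{}')\equiv\Delta+t_x\,\iota S_s(W)+\iota\,\epsilon_x.
\end{equation}
Here $t_x\in\RR$, and $\epsilon_x$ is a linear combination of fixed geometric classes whose coefficients tend to zero as $x\to\infty$.

\smallskip\noindent\emph{Step 2: the Hodge index theorem.}
Let $\ol M,\ol M{}',\ol M_2,\dots,\ol M_{d-s}$ be ample on $\CX$. Put
$$v(M)=\deg(S_s(W)\cdot M\cdot M_2\cdots M_{d-s}),\qquad w(M)=\Delta(M\cdot M_2\cdots M_{d-s}).$$
Since $W$ is nef on $X$, the class $S_s(W)$ is nonnegative on effective cycles. Every subvariety is a component of a complete intersection, so the hypothesis gives $v(M),v(M')>0$. On $\PP(W')$, consider the form
$$\pair{a,b}=\wh\deg\big(a\cdot b\cdot\ol N_x^{\,n-1}\cdot\ol M_2\cdots\ol M_{d-s}\big).$$

We claim that all intersection numbers formed from $\ol N_x$, $\iota$ and our fixed ample bundles are $O(\log x)$. Choose $C'$ such that $\ol A=\ol{\CO(1)}+C'\ol L$ is nef on $\PP(W)$. On a common modification of $\PP(W)$ and $\PP(W')$, the class $\ol A+C\log x\cdot\iota-\ol N_x$ is the sum of a nef class and an effective vertical divisor. So replacing the factors $\ol N_x$ one at a time by $\ol A+C\log x\cdot\iota$ can only increase these nonnegative numbers. The claim follows from $\iota^2=0$.

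By $S_{s+1}(W)=0$, Proposition \ref{nef} and (\ref{approx}), we have
\begin{gather*}
\pair{\iota,\ol N_x}=O(1/x),\qquad\pair{\iota,\ol M}=v(M)+O(1/x),\qquad\pair{\ol N_x,\ol N_x}\ge0,\\
\pair{\ol N_x,\ol M}=w(M)+(t_x+nC\log x)\,v(M)+o(1),
\end{gather*}
and similarly for $M'$. Put
$$a=\ol N_x-\frac{\pair{\iota,\ol N_x}}{\pair{\iota,\ol M{}'}}\ol M{}',\qquad b=\ol M-\frac{\pair{\iota,\ol M}}{\pair{\iota,\ol M{}'}}\ol M{}'.$$
Both are orthogonal to $\iota$. By the Hodge index theorem, the form is negative semidefinite on their span. The estimates above give
$$0\le-\pair{a,a}\le O(x^{-1}\log x),\qquad0\le-\pair{b,b}\le O(\log x).$$
By the Cauchy--Schwarz inequality, $\pair{a,b}\to0$. On the other hand,
$$\pair{a,b}=w(M)-\frac{v(M)}{v(M')}\,w(M')+o(1).$$
Hence $w(M)/v(M)=w(M')/v(M')$.

\smallskip\noindent\emph{Step 3: arbitrary subvarieties.}
Changing one factor at a time and using linearity, we find $c_0$ such that the assertion holds for every product of $d-s$ divisors on $X$. The same argument applies to every alteration of $\CX$. The constant is the same, as one sees from divisors pulled back from $X$.

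Given $Z$, blow it up and pass to an alteration. Intersect the exceptional divisor with $d-s-1$ ample divisors. The push-forward of this cycle is a positive multiple of $Z$, which completes the proof.
\end{proof}

\section{Vanishing of the constant}\label{sec constant}

To prove Theorem \ref{schur}, we compare a given family with a product of Shimura curves. We first show how to put two families into one projective base, and then compute on the curves.

\subsection{Connecting two families}

The \emph{lattice} of a family is the $O_E$-module $H_1(A_P,\ZZ)$, with its Riemann form, for a point $P\in X(\CC)$. After fixing a totally imaginary element of $E$, we view it as a lattice in a hermitian space.

\begin{pro}\label{connect}
Let $\CA_1/\CX_1$ and $\CA_2/\CX_2$ be families of rank $n$ with isometric lattices. Assume that $g(n-1)\ge\dim X_i+3$ for $i=1,2$. Then, after alterations, both are pulled back from one family over an arithmetic variety.
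\end{pro}

\begin{proof}
After finite covers, $X_1$ and $X_2$ map to the same geometrically connected component $S$ of the unitary moduli space with level three structure. Its dimension is $\sum_vr_vs_v$, summed over the real places of $F$.

Zarhin's construction $A\mapsto(A\times A^t)^4$ gives a finite map from $S$ to a coarse moduli space of principally polarized abelian varieties. Let $\CS$ be the normalization in $S$ of the minimal compactification of that space over $O_K$ \cite[V.2]{FC}. Let $\partial\CS$ be the preimage of the boundary. The closure $\CZ$ of the images of $X_1$ and $X_2$ does not meet $\partial\CS$, since the $\CA_i$ are abelian schemes over proper bases.

Let $y\in\partial\CS$. Choose a complete discrete valuation ring whose generic point maps to that of $S$ and whose closed point maps to $y$. After an extension, the abelian variety has semistable reduction, with nonzero toric part. The character group has some rank $t\ge1$ over $O_E$. So the abelian part $B$ of the Raynaud extension has signature $(r_\sigma-t)_\sigma$. In particular, $\partial\CS$ is empty if some $r_\sigma$ is zero, and in that case we put $Y=S$.

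Otherwise, the geometric generic fiber of $B$ is defined over a field of transcendence degree at most
$$m=\sum_v(r_v-1)(s_v-1)=\dim S-g(n-1).$$
The image of $y$ in the boundary classifies the special fiber of a principally polarized abelian scheme isogenous to $B^8$. So it lies in a closed subset of dimension at most $m+1$. Hence $\dim\partial\CS\le m+1$.

We now cut $\CS$ by $m+2$ hypersurfaces containing $\CZ$. At each step, prime avoidance gives an equation of large degree which vanishes on $\CZ$ and at no generic point of what remains of $\partial\CS$. We may add to it any equation of $\CZ$ of the same degree which is divisible by the positive residue characteristics of those points. These sums are Zariski dense in the linear system. So we can also avoid the generic points of characteristic zero, and apply Bertini's irreducibility theorem on the generic fiber away from $\CZ$. Every component of the cut in the generic fiber has dimension at least $g(n-1)-2>\dim X_i$, so none lies in $\CZ$. The result is an irreducible projective variety $Y\subset S$ which contains the images of the $X_i$, and whose closure avoids $\partial\CS$.

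In both cases, the closure of $Y$ has an alteration which maps to the moduli stack of principally polarized abelian varieties. Thus $(A\times A^t)^4$ extends to an abelian scheme on it. Homomorphisms of abelian schemes over a normal base extend from the generic point \cite[I.2.7]{FC}. So the direct factor $A$ extends, together with its $O_E$-action and its polarization. For the same reason, its pull-backs to suitable alterations of the $\CX_i$ are the $\CA_i$.
\end{proof}

\begin{lem}\label{lattices}
Let $s\ge1$. Let $\Lambda$ and $\Lambda_0$ be lattices of signatures $(r,s)$ and $(s,s)$ at $\tau$. There are lattices $\Lambda_1,\Lambda_2$ of arbitrarily large rank, with integral Riemann forms and with $s_\tau=0$, such that
$$\Lambda\oplus\Lambda_1\simeq\Lambda_0\oplus\Lambda_2.$$
\end{lem}

\begin{proof}
The lattices $\Lambda_0\oplus\Lambda_0$ and $\Lambda\oplus\Lambda_0$ have $s_\tau=2s$, which is even. By Landherr's classification of hermitian spaces, there are lattices $\Lambda_1$ and $\Lambda_2$ with $s_\tau=0$ which agree with them, respectively, at all places of $F$ other than $\tau|_F$. Then $\Lambda\oplus\Lambda_1$ and $\Lambda_0\oplus\Lambda_2$ lie in the same genus.

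The special unitary group of this genus is noncompact at $\tau$. By strong approximation, the isometry class of a translate of the lattice by a finite-adelic unitary transformation depends only on the determinant of the transformation. Every determinant is realized by a transformation acting only on the second summand. So we can move $\Lambda_2$ in its genus to obtain an isometry. To increase the ranks, add a common summand to $\Lambda_1$ and $\Lambda_2$.
\end{proof}

\subsection{Shimura curves over $\QQ$}

Let $D$ be $3\cdot7$ or $11\cdot19$. Let $O_B$ be a maximal order containing $\ZZ[i]$ in the indefinite quaternion algebra of discriminant $D$. The stack of abelian surfaces with quaternionic multiplication by $O_B$ is proper over $\ZZ$. Let $\ol\omega$ be its Hodge line bundle, with the metric $(2\pi)^{-2}\int|\alpha\wedge\bar\alpha|$. Kudla--Rapoport--Yang \cite[Thm.~1.0.5]{KRY} proved
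\begin{equation}\label{KRY}
\frac{\wh\deg\,\ol\omega^2}{2\deg\omega}=-\frac{\zeta'(-1)}{\zeta(-1)}-\frac12+\sum_{p\mid D}\frac{p+1}{4(p-1)}\log p.
\end{equation}
For this normalization, see \cite[\S1.2]{Yu1} and \cite{Yu2}.

Choose a polarization which induces the involution $b\mapsto i^{-1}\bar bi$. After an alteration we obtain a family for $\QQ(i)$, of signature $(1,1)$, whose base has a curve $C_D$ as generic fiber. Define $c_D$ by $\Delta(C_D)=c_D\deg W$.

\begin{lem}\label{curve}
We have $c_D\in\sum_{p\mid D}\QQ\log p$.
\end{lem}

\begin{proof}
For large $K$, the algebra $O_B\otimes O_K[1/D]$ is a matrix algebra. Away from $D$, Morita equivalence gives $\Omega=W_0\otimes P$ and $H/\Omega=Q_0\otimes P$, where $W_0,Q_0$ are line bundles and $P$ is constant of rank two. Both Hodge metrics are compatible with the Rosati involution, so they are tensor product metrics with the same metric on $P$. Hence, away from $D$, there is an isometry
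$$(W\otimes Q^{-1})^{\otimes2}\simeq\det\Omega\otimes\det(H/\Omega)^{-1}.$$
The right side is the product of the Hodge line bundles of $\CA$ and $\CA^t$, with their Faltings metrics. It is isomorphic to $\ol\omega^{\otimes2}$, since $\CA$ also has a principal polarization. So $\ol W-\ol Q$ and $\ol\omega$ differ by a vertical $\QQ$-divisor above $D$, and $\deg\omega=2\deg W$.

Since $\ol W+\ol Q\equiv\beta_1\iota$, we have
$$\Delta(C_D)=\frac14\,\wh\deg(\ol W-\ol Q)^2-\deg\beta_2,\qquad\deg\beta_2=-\Big(\frac{\zeta'(-1)}{\zeta(-1)}+\frac12\Big)\deg W.$$
The lemma now follows from (\ref{KRY}).
\end{proof}

\subsection{Proof of Theorem \ref{schur}}

By Lemma \ref{reduction}, it suffices to consider a family $\CA/\CX$ with $\dim X=s\ge1$. By Lemma \ref{operations}(2), we may assume that $E$ contains $\QQ(i)$, and we may extend the family on $C_D$ to $O_E$ without changing $c_D$.

Let $\CA_0$ be the product of $s$ copies of this family, over $C_D^s$. It has signature $(s,s)$ at $\tau$. Write $w$ for the line bundle $W$ on $C_D$. The class $\wh S_{s+1}$ for $\CA_0$ is the sum of all monomials of degree $s+1$ in the $s$ pull-backs of $\ol w$. A monomial which omits one factor has degree zero. Also, $\beta_1$ and $\beta_2$ are sums over the factors, and $\beta_k=0$ for $k\ge3$. Therefore
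$$\deg S_s(W(\CA_0))=(\deg w)^s>0,\qquad\Delta(C_D^s)=s\,c_D(\deg w)^s.$$

Apply Lemma \ref{lattices} to the lattices of $\CA$ and $\CA_0$. An orthogonal basis of $\Lambda_i\otimes\QQ$ defines a CM abelian variety with lattice $\Lambda_i$. It extends to a constant family $\CB_i$ with $Q_\tau(\CB_i)=0$. By Proposition \ref{connect}, the families $\CA\times\CB_1$ and $\CA_0\times\CB_2$ are pulled back from a single family. Proposition \ref{rigid} applies to that family. Together with Lemma \ref{operations}(3), it gives
\begin{equation}\label{universal}
\Delta(X)=s\,c_D\deg S_s(W).
\end{equation}

This holds for every $\CA$ and for both values of $D$. Taking $X=C_{209}$ and $D=21$, we get $c_{209}=c_{21}$. The logarithms of distinct primes are linearly independent over $\QQ$, so Lemma \ref{curve} shows that $c_{21}=0$. Then (\ref{universal}) gives $\Delta(X)=0$. \qed

\section{Proofs of the height formulas}\label{sec proofs}

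We first identify the term of degree one with a sum of heights of CM points. Then we deduce Theorem \ref{main} and Corollary \ref{MR}.

\subsection{The term of degree one}\label{degree one}

For any family, put $u(\CA,\tau)=\frac12(\beta_1(\tau)-\beta_1(\tau c))$. It is additive under products. It does not depend on the polarization, since a change of polarization multiplies the metrics of $\det H_\tau$ and $\det H_{\tau c}$ by the same factor.

\begin{lem}\label{isogeny}
Two $O_E$-isogenous constant families have the same $u(\cdot,\tau)$.
\end{lem}

\begin{proof}
Choose the polarizations so that the isogeny $f$ is an isometry. At a place above $p$, consider the modules $M_0$ of (\ref{window}) for $R=O_{\CC_p}$. They are free over $\BA\otimes O_E$, by Nakayama's lemma. This ring is a product of rings of ramified Witt vectors. Each factor belongs to a prime $\gq\mid p$ of $E$, and a uniformizer $\varpi$ of $E_\gq$ is a prime element in it.

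The determinant of $f$ divides a power of $p$. So in each factor it is a unit times a power of $\varpi$. After localization at $(\varpi)$, the element $\xi$ is a unit, and $M_1=M_0$. Frobenius permutes the factors belonging to $\gq$ transitively, so (\ref{window}) shows that they all have the same exponent $m_\gq$. The determinant of $f$ on the $\gq$-part of $H$ has the same valuation as the order of $(\ker f)[\gq^\infty]$. Hence this order is $\mathrm N\gq^{m_\gq}$, and $m_\gq$ does not depend on the chosen place.

The determinant of $f$ on $H_\sigma$ therefore generates the ideal $\sigma(\prod\gq^{m_\gq})O_K$. Its norm does not depend on $\sigma$, which proves the lemma.
\end{proof}

In particular, $u(\Phi,\tau)$ is well defined for a CM type $\Phi$.

\begin{lem}\label{additive}
If the signature of $\CA$ is the sum of the characteristic functions of CM types $\Phi_1,\dots,\Phi_n$, then $u(\CA,\tau)=\sum_iu(\Phi_i,\tau)$.
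\end{lem}

\begin{proof}
By Lemma \ref{flat}, we may replace $\CA$ by one of its fibers. By weak approximation, its hermitian space has an orthogonal basis whose lines have types $\Phi_1,\dots,\Phi_n$. This basis defines a constant family $\CA'$ with the same lattice, isogenous to a product of CM abelian varieties of these types. After adding a common factor, Proposition \ref{connect} puts $\CA$ and $\CA'$ into one family. Now apply Lemmas \ref{flat} and \ref{isogeny}.
\end{proof}

We may thus write $u(\br,\tau)$, and this is additive in $\br$. The next comparison follows the method of \cite[\S2.2]{YZ}.

\begin{lem}\label{faltings}
For every CM type $\Phi$,
$$h(\Phi)=\sum_{\tau\in\Phi}u(\Phi,\tau)-\frac12\sum_{\tau\in\Phi,\ \sigma\notin\Phi}\rho(\sigma,\tau).$$
The mean over $\Phi$ of the subtracted term is $\frac14\log(d_{E/F}d_F)$.
\end{lem}

\begin{proof}
Over $O_{\CC_p}$, the algebra $O_E\otimes O_{\CC_p}$ has one generator $t$. So $H\simeq O_{\CC_p}[t]/\prod_\sigma(t-t_\sigma)$, and $t_\sigma-t_\tau$ generates $\ga_{\sigma,\tau}$. The submodule $\Omega$ is generated by $\prod_{\sigma\notin\Phi}(t-t_\sigma)$. Vandermonde's determinant gives
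\begin{align*}
\sum_{\tau\in\Phi}\beta_1(\tau)&=\wh\deg\,\ol\Omega+\sum_{\{\sigma,\tau\}\subset\Phi}\rho(\sigma,\tau)+\sum_{\tau\in\Phi,\ \sigma\notin\Phi}\rho(\sigma,\tau),\\
\sum_{\tau\in\Phi}\beta_1(\tau c)&=\wh\deg\,\ol{H/\Omega}+\sum_{\{\sigma,\tau\}\subset\Phi}\rho(\sigma c,\tau c).
\end{align*}
We have $\rho(\sigma c,\tau c)=\rho(\sigma,\tau)$. The difference of the two degrees on the right is the sum of the Faltings heights of $A$ and $A^t$, which is $2h(\Phi)$. This proves the formula.

The mean is obtained from the identities $\rho(\tau c,\tau)=\frac1{2g}\log d_{E/F}$ and $\sum_\sigma\rho(\sigma,\tau)=\frac1{2g}\log(d_{E/F}d_F^2)$.
\end{proof}

Galois conjugation gives $u(\gamma\Phi,\gamma\tau)=u(\Phi,\tau)$. So by Lemma \ref{faltings}, the averaged formula (\ref{averaged}) is equivalent to
\begin{equation}\label{mean}
\frac1{2^{g-1}}\sum_{\Phi\ni\tau}u(\Phi,\tau)=-\frac1{2g}\frac{L'(0,\eta)}{L(0,\eta)}.
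\end{equation}

\subsection{Proof of Theorem \ref{main}}

We have $\wh\lambda^{rs+1}=\sum_\mu f^\mu\wh S_\mu(\ol W)$, where $\mu$ runs through the partitions of $rs+1$ with at most $r$ parts. Each such $\mu$ has $\mu_1>s$. So Theorem \ref{schur} gives
$$\wh\lambda^{rs+1}\equiv\iota\sum_{k=1}^n\beta_kq_k.$$
By Lemma \ref{operations}(1), this remains true when the metrics of $W$ and $Q$ are multiplied by $e^{-1}$. The degree of the left side then increases by $(rs+1)r\deg\lambda^{rs}$, and that of the right side by $n\deg q_1$. Hence the term $k=1$ contributes $\frac rn\beta_1(\tau)$ to the normalized height. This gives the first formula.

For the second, write $\br$ as the sum of CM types $\Phi_1,\dots,\Phi_n$. Exactly $r$ of them contain $\tau$. For the other $s$, we use $u(\Phi_i,\tau)=-u(\Phi_i,\tau c)$. The formula now follows from Lemma \ref{additive} and (\ref{mean}). \qed

\subsection{Proof of Corollary \ref{MR}}

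Let $R$ be the polynomial ring over $\QQ$ in the symbols $c_1(W),\dots,c_r(W),c_1(Q),\dots,c_s(Q)$. For $f\in R$, let $\wh f$ be the corresponding arithmetic class. The elements $\vartheta_k=\ch_k(W)+\ch_k(Q)$, for $1\le k\le n$, form a regular sequence. The ideal $I$ which they generate maps to zero in $H^*(X(\CC),\RR)$. So there is an $R$-linear map
$$\partial:I\lra H^*(X(\CC),\RR),\qquad\partial\vartheta_k=\beta_k.$$
This formula also holds for $k>n$, where $\vartheta_k\in I^2$ and $\beta_k=0$. The set $I'$ of all $f\in I$ with $\wh f\equiv\iota\,\partial f$ is an ideal. We must show that it contains the relevant multiples of $\vartheta_k$.

By Lemma \ref{flat}, $\vartheta_1\in I'$. By Theorem \ref{schur} and (\ref{series}), $S_j(W)\in I'$ for $j>s$. Now consider $\CA^t$, with the transposed action of $O_E$ and a multiple of the inverse polarization. Up to a common constant twist, its bundles $(\ol W_\sigma,\ol Q_\sigma)$ are $(\ol Q{}_\sigma^\vee,\ol W{}_\sigma^\vee)$. By (\ref{geometric}), this exchange multiplies both $\Theta_k$ and $\beta_k$ by $(-1)^k$. So Theorem \ref{schur} for $\CA^t$ gives $S_j(Q)\in I'$ for $j>r$.

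Let $\mathsf H$ be the cohomology ring of $\mathrm{Gr}(r,n)$. The quotient of $R$ by these three sets of relations is
$$(\mathsf H\otimes\mathsf H)/(\lambda\otimes1-1\otimes\lambda),$$
and the image of $\vartheta_k$ in it is $\ch_k(W)\otimes1-1\otimes\ch_k(W)$.

If $k+j\ge rs-1$, the degree $k+j$ part of $\mathsf H$ is spanned by $\lambda^{k+j}$. So $\vartheta_k\lambda^j$ vanishes in the quotient.

Next, the automorphism $(-1)^{\deg}$ of the second factor takes $\lambda\otimes1-1\otimes\lambda$ to an ample class on $\mathrm{Gr}(r,n)^2$. By the hard Lefschetz theorem, the quotient vanishes in all degrees greater than $rs$.

Finally, if $\min(r,s)\le1$, then $\lambda$ generates $\mathsf H$, and $\vartheta_k$ itself vanishes in the quotient. This proves the three assertions. \qed

\end{document}
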